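\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}

\newcommand{\Can}{\mathfrak{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\md}{mid}
\DeclareMathOperator{\rad}{rad}

\title[Nonlinear Fixed Point Theorems for $nV$]{Nonlinear Fixed Point Theorems for the Higher Dimensional Thompson Groups $nV$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brin's groups $nV$ are finitely presented simple groups, and Sauer and Schesler
proved that they have property (T) for large $n$. We show that for every
$n\ge2$, every isometric action of $nV$ on a complete $\mathrm{CAT}(0)$ space
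$X$ has a fixed point, provided that at least one sequence of graphs is an
expander with respect to $X$. The same holds for all uniformly convex Busemann
spaces. As a corollary, $nV$ has the fixed point property on any suitably closed
class of such spaces on which some infinite, finitely generated, residually
finite group has it.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{B1} Brin defined a group $nV$ of homeomorphisms of the $n$-th power of
the Cantor set $\Can$, with $1V$ equal to Thompson's group $V$. These groups are
simple \cite{B3}, and Hennig and Matucci \cite{HM} wrote down a finite
presentation for each of them. Farley \cite{Fa} proved that $V$ acts properly on
a Hilbert space. For $n\ge2$ there are fixed point theorems in finite dimension
(see \cite{Ge}, \cite{Ka}), but they hold for $V$ as well. Recently Sauer and
Schesler \cite{SS} showed that $nV$ has property (T), that is, the fixed point
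property for Hilbert spaces, when $n$ is large enough. They ask whether this is
true of $2V$.

Here we prove a fixed point theorem which needs no linear structure and no bound
on the dimension, and which holds for every $n\ge2$. Following Mendel and Naor
\cite{MN2}, say that a metric space $X$ \emph{admits an expander} if there are
arbitrarily large finite regular graphs $\Omega$ of a fixed degree, and a
constant $\gamma$, such that every map $f\colon\Omega\to X$ satisfies
\[
\frac1{|\Omega|^2}\sum_{\omega,\omega'}d(f(\omega),f(\omega'))^2
\le\frac{\gamma}{|\Omega|}\sum_{\omega\sim\omega'}d(f(\omega),f(\omega'))^2 .
\]
Our main result is Theorem \ref{thm:main}: \emph{if $n\ge2$ and $X$ is a
complete uniformly convex Busemann space which admits an expander, then every
isometric action of $nV$ on $X$ has a fixed point.} The graphs need have nothing
to do with the group or with the action.

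The theorem covers Hadamard manifolds of finite or infinite dimension, all
complete $\mathrm{CAT}(0)$ spaces with Izeki--Nayatani invariant less than $1$,
and all uniformly convex Banach spaces. It also covers the $\mathrm{CAT}(0)$
space of \cite{MN2}, for which random regular graphs fail to be expanders. The
case of Hilbert spaces is property (T) for $2V$. Since finite quotients are a
source of expanders, fixed point theorems for residually finite groups carry
over to $nV$, although $nV$ has no nontrivial finite quotient (Corollary
\ref{cor:rf}). The proof also applies to the twisted Brin--Thompson groups of
\cite{BZ}, so every countable group embeds in a finitely generated simple group
with the same property.

We do not remove the hypothesis on $X$. Whether every complete
$\mathrm{CAT}(0)$ space admits an expander is a question from \cite{MN2} (see
also \cite{EMN}), and we know of no space which does not. A positive answer
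would give fixed points for $nV$ on all complete $\mathrm{CAT}(0)$ spaces.

The closest earlier results concern random groups, and are due to Gromov
\cite{Gr}, Izeki, Kondo and Nayatani \cite{IKN}, and Naor and Silberman
\cite{NS}. There the expander must have large girth, and the group is built from
it. In our theorem there is no condition on the girth, and the one explicit
group $2V$ serves for all the spaces at once.

Several ingredients are borrowed. The elements in Section \ref{sec:almost} are
the outputs of the pseudorandom generator of Impagliazzo, Nisan and Wigderson
\cite{INW}. Proposition \ref{prop:explicit} is a variant of the zig-zag
construction of Reingold, Vadhan and Wigderson \cite{RVW}, which Mendel and Naor
\cite{MN1} adapted to metric spaces. The simulation of circuits by short words
in $2V$ goes back to Birget \cite{Bi}. Commuting subgroups also play the central
role in \cite{SS}, although the argument there is different.

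\section{The key idea and the plan of the proof}

Suppose that $a,b$ are commuting involutions and that $ab$ moves a point $y$ by
a distance $\ell$. Then either $b$ moves the midpoint of $y$ and $ay$ by at most
$\theta\ell$, or the same is true with $a$ and $b$ exchanged, where $\theta<1$
is a constant. Now cut $\Can^n$ into $2^k$ slabs and put a copy of an involution
$s$ in each of them. Halving $k$ times, we find a single copy of $s$ whose
displacement is at most $\theta^k$ times that of the product of all the copies.
When $n\ge2$, the baker's map lets us write this product as a word of length
$O(k)$. This is the only place where $n\ge2$ is needed.

The difficulty is to do this for all generators at the same point, since the
midpoints depend on $s$. If the generators in the various slabs were chosen
independently at random, we could average the midpoints. But then the product
would be exponentially long. An expander for $X$ lets us replace independent
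choices by choices which a small circuit can compute, and small circuits give
short words.

Section \ref{sec:spaces} contains the geometry and Section \ref{sec:words} the
estimates of word length. In Section \ref{sec:almost} we combine them to find a
nearby point which is almost fixed by a smaller copy of $nV$. In Section
\ref{sec:fixed} we iterate along a nested sequence of such copies to get a fixed
point.

\section{\label{sec:spaces}Uniformly convex spaces}

\subsection{Midpoints}

\begin{defin}
A complete geodesic metric space $X$ is a \emph{Busemann space} if the distance
between any two affinely parametrized geodesics is a convex function of the
parameter. Geodesics are then unique, and we write $\md(x,y)$ for the midpoint
of $x$ and $y$. The space is \emph{uniformly convex} if for each $\varepsilon>0$
there is $\kappa(\varepsilon)\in(0,1)$ such that
\[
d(z,x),\,d(z,y)\le R\ \text{ and }\ d(x,y)\ge\varepsilon R
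\quad\Longrightarrow\quad d(z,\md(x,y))\le(1-\kappa(\varepsilon))R .
\]
\end{defin}

Complete $\mathrm{CAT}(0)$ spaces and uniformly convex Banach spaces are
examples. From now on $X$ is a uniformly convex Busemann space, and all actions
are by isometries. For an isometry $g$ put $\ell(g,x)=d(x,gx)$. The functions
$d(z,\cdot)$ and $\ell(g,\cdot)$ are convex along geodesics, and so are their
squares. The function $\ell(g,\cdot)$ is $2$-Lipschitz. If $b$ commutes with
$g$, then $\ell(g,by)=\ell(g,y)$, and hence
\begin{equation}\label{eq:commute}
\ell(g,\md(y,by))\le\ell(g,y).
\end{equation}
A nonempty bounded set has a unique circumcenter, because uniform convexity
makes every minimizing sequence of centers a Cauchy sequence. So a group with a
bounded orbit fixes the circumcenter of that orbit.

\begin{lem}\label{lem:involutions}
There is $\theta<1$ such that, for all commuting isometries $a,b$ with
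$a^2=b^2=1$ and all $y\in X$,
\[
\ell(b,\md(y,ay))^2+\ell(a,\md(y,by))^2\le2\theta^2\,\ell(ab,y)^2 .
\]
\end{lem}

\begin{proof}
Put $p=\md(y,ay)$, $q=\md(y,by)$ and $\ell=\ell(ab,y)=d(ay,by)$. By convexity
$d(p,q)\le\ell/2$. Since $ap=p$ and $bq=q$, each of $p,bp$ is at distance
$d(p,q)$ from each of $q,aq$. Hence $d(p,bp)\le\ell$ and $d(q,aq)\le\ell$. If
$d(p,bp)\ge\ell/2$, then $q$ and $aq$ both lie within $(1-\kappa(1))\ell/2$ of
$\md(p,bp)$, so $d(q,aq)\le(1-\kappa(1))\ell$. Thus we may take
$2\theta^2=1+\max\{1/4,(1-\kappa(1))^2\}$.
\end{proof}

\begin{lem}\label{lem:midpoint}
For each $\varepsilon>0$ there is $\eta>0$ such that, for all $x,y,z\in X$ and
with $A=\frac12(d(z,x)^2+d(z,y)^2)$,
\[
d(z,\md(x,y))^2\le(1+\eta\varepsilon)A-\eta\,d(x,y)^2 .
\]
\end{lem}

\begin{proof}
Let $R\ge R'$ be the distances from $z$ to the two points $x,y$, and put
$T=A-d(z,\md(x,y))^2$. Convexity gives $T\ge(R-R')^2/4\ge0$, which settles the
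case $d(x,y)^2\le\varepsilon A$. Otherwise $d(x,y)\ge\sqrt{\varepsilon/2}\,R$.
Put $\kappa=\kappa(\sqrt{\varepsilon/2})$. If $R'\le(1-\kappa/2)R$, then
$T\ge\kappa^2R^2/16$. If not, then
$T\ge(1-\kappa/2)^2R^2-(1-\kappa)^2R^2\ge\kappa^2R^2/4$. As $d(x,y)\le2R$, the
value $\eta=\kappa^2/64$ works.
\end{proof}

\subsection{Expanders}

The symbol $\E$ denotes the average over independent, uniformly distributed
variables. For a finite set $\Omega$, a map $f\colon\Omega\to X$ and a
permutation $\pi$ of $\Omega$, define
\[
\|f\|^2=\E\,d(f(\omega),f(\omega'))^2,\qquad
\|f\|_\pi^2=\E\,d(f(\omega),f(\pi\omega))^2 .
\]

\begin{defin}
Permutations $\pi_1,\dots,\pi_r$ of $\Omega$ are \emph{$\gamma$-expanding} if
$\|f\|^2\le\gamma\sum_i\|f\|_{\pi_i}^2$ for every $f\colon\Omega\to X$.
\end{defin}

The oriented edges of an $r$-regular graph split into $r$ permutations. So $X$
admits an expander exactly when, for some $r$ and $\gamma$, there are
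arbitrarily large sets with $r$ permutations that are $\gamma$-expanding.

Suppose that $r$ is a power of $2$. A \emph{step} is an entry of the list
$1,\pi_1,1,\pi_2,\dots,1,\pi_r$, and is specified by $\log_2(2r)$ binary
digits. Given $t$ and a binary word $u$ of some fixed length at least
$t\log_2(2r)$, let $\tau_u$ be the product of the $t$ steps specified by the
initial digits of $u$. We call $(\tau_u)$ the \emph{walk of length $t$}.

\begin{lem}\label{lem:walk}
Let $\pi_1,\dots,\pi_r$ be $\gamma$-expanding, with $r$ a power of $2$, and let
$(\tau_u)$ be the walk of length $t$. For each $f\colon\Omega\to X$ there is
$\bar f\colon\Omega\to X$ such that
\begin{itemize}
\item[(a)] $\varphi(\bar f(\omega))\le\E_u\,\varphi(f(\tau_u\omega))$ for every
$\omega$ and every convex $\varphi\colon X\to\mathbb R$,
\item[(b)] $\|\bar f\|\le2c^t\|f\|$, where $c<1$ depends only on $r$, $\gamma$
and $X$.
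\end{itemize}
The same statement holds with $\tau_u^{-1}$ in place of $\tau_u$.
\end{lem}

\begin{proof}
Start from the list $f(\omega),f(\pi_1\omega),\dots,f(\omega),f(\pi_r\omega)$
and repeatedly replace consecutive pairs by their midpoints, until one point
$Mf(\omega)$ is left. For convex $\varphi$,
\[
\varphi(Mf(\omega))\le\frac1r\sum_i\varphi\bigl(\md(f(\omega),f(\pi_i\omega))\bigr)
\le\frac1{2r}\sum_i\bigl(\varphi(f(\omega))+\varphi(f(\pi_i\omega))\bigr).
\]
Hence $\bar f=M^tf$ satisfies (a). Put $\rad(f)^2=\inf_z\E\,d(z,f(\omega))^2$,
so that $\rad(f)\le\|f\|\le2\rad(f)$. The first inequality above and Lemma
\ref{lem:midpoint}, with $\varepsilon=1/(2r\gamma)$, give for every $z$
\[
\E\,d(z,Mf(\omega))^2\le(1+\eta\varepsilon)\,\E\,d(z,f(\omega))^2
-\frac{\eta}{r\gamma}\|f\|^2 .
\]
Therefore $\rad(Mf)^2\le(1-\eta\varepsilon)\rad(f)^2$, and (b) follows. For the
last statement, note that the $\pi_i^{-1}$ are also $\gamma$-expanding, and that
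their walk of length $t$ has the same distribution as $\tau_u^{-1}$.
\end{proof}

We next show that any expander can be traded for one that is easy to compute. A
\emph{circuit} is a Boolean circuit whose gates have at most two inputs.

\begin{prop}\label{prop:explicit}
Suppose that $X$ admits an expander. Then there are $\gamma$, $m\ge1$ and a
power of two $r$ with the following property. For each multiple $L$ of $m$, the
set $\{0,1\}^L$ has $r$ permutations that are $\gamma$-expanding and are
computed by circuits of size polynomial in $L$.
\end{prop}

\begin{proof}
By hypothesis there are arbitrarily large sets $\Omega_0$ with
$\gamma_0$-expanding permutations $\pi_1,\dots,\pi_{r_0}$. Enlarge $\Omega_0$ to
a set $\Omega_1$ whose size is a power of $2$ less than $2|\Omega_0|$, and
extend each $\pi_i$ by the identity. Let $\iota$ be an involution of $\Omega_1$
which maps the new points into $\Omega_0$. Let $p\colon\Omega_1\to\Omega_0$ be
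the identity on $\Omega_0$ and equal to $\iota$ elsewhere. Its fibers have at
most two points, so for $f\colon\Omega_1\to X$ we have
\[
\|f\|\le2\|f\|_\iota+\|f\circ p\|,\qquad
\|f\circ p\|^2\le4\gamma_0\sum_i\|f\|_{\pi_i}^2 .
\]
Thus, for infinitely many $m$, the set $\{0,1\}^m$ has $r_0+1$ permutations that
are $\gamma_1$-expanding, where $\gamma_1=4+4\gamma_0$.

Let $r\ge r_0+2$ be a power of $2$ and put $\gamma=81\gamma_1+16$. Choose $t$ so
that $2c^t\le1/2$, where $c$ is the constant of Lemma \ref{lem:walk} for $2r$
and $2\gamma$. Then fix one of the above values of $m$ with $m\ge t\log_2(4r)$.

We use induction on $L$, the case $L=0$ being trivial. Write $L=L'+L''+m$, where
$L',L''\le L/2$ are multiples of $m$, and let
$\Omega=\{0,1\}^{L'}\times\{0,1\}^{L''}$. Changing one factor at a time, we see
that the $2r$ permutations of the two factors are $2\gamma$-expanding on
$\Omega$. Let $(\tau_u)$, $u\in\{0,1\}^m$, be their walk of length $t$. For
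$f\colon\Omega\to X$, Lemma \ref{lem:walk} gives $\|\bar f\|\le\|f\|/2$ and
$\E\,d(f(\omega),\bar f(\omega))^2\le\E_u\|f\|_{\tau_u}^2$. By the triangle
inequality,
\begin{equation}\label{eq:power}
\|f\|^2\le16\,\E\,d(f(\omega),f(\tau_u\omega))^2 .
\end{equation}

On $\{0,1\}^L=\Omega\times\{0,1\}^m$ take the $r_0+1$ permutations of the last
factor, the permutation $\pi(\omega,u)=(\tau_u\omega,u)$, and enough copies of
the identity to make $r$ in all. Given $F\colon\Omega\times\{0,1\}^m\to X$, put
$\beta^2=\E\,d(F(\omega,u),F(\omega,u'))^2$. Going from $(\omega,u')$ through
$(\omega,u)$ and $(\tau_u\omega,u)$ to $(\tau_u\omega,u')$, we get
\[
\bigl(\E\,d(F(\omega,u'),F(\tau_u\omega,u'))^2\bigr)^{1/2}\le2\beta+\|F\|_\pi .
\]
Applying \eqref{eq:power} to each $F(\cdot,u')$ yields
$\|F\|\le9\beta+4\|F\|_\pi$. Also $\beta^2\le\gamma_1\sum\|F\|_{\pi'}^2$, the
sum being over the permutations $\pi'$ of the last factor. By the
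Cauchy--Schwarz inequality our $r$ permutations are $\gamma$-expanding.

Finally, $t$, $r$ and $m$ are constants. So the largest size $Q(L)$ of the
circuits for lengths up to $L$ satisfies $Q(L)\le C(Q(L/2)+L)$ for a constant
$C$, and $Q$ is bounded by a polynomial.
\end{proof}

\section{\label{sec:words}Short words in $nV$}

\subsection{Generators and copies}

Let $\Can=\{0,1\}^{\mathbb N}$ and $n\ge2$. A \emph{box} is a set
$w_1\Can\times\dots\times w_n\Can$, where the $w_i$ are binary words. A
bijection between clopen subsets of $\Can^n$ is \emph{admissible} if its domain
is a finite union of boxes on each of which it replaces the $n$ prefixes by
others. The group $nV$ consists of the admissible bijections of $\Can^n$, acting
on the left. Any two nonempty clopen sets can be cut into the same number of
boxes, so there is an admissible bijection between them. Applying this to
complements gives the following.

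\medskip
\noindent(E)\ \ If $U,U'$ are proper nonempty clopen subsets of a clopen set
$W$, then each admissible bijection $U\to U'$ extends to an element of $nV$
supported in $W$.
\medskip

An admissible bijection $e\colon\Can^n\to U$ defines an endomorphism of $nV$,
which sends $g$ to the element equal to $ege^{-1}$ on $U$ and to the identity
elsewhere. By (E), all such endomorphisms with $U\ne\Can^n$ are conjugate under
$nV$. For a binary word $w$, the \emph{slab} $[w]$ is $w\Can\times\Can^{n-1}$,
and $\lambda_w$ is the endomorphism defined by adding the prefix $w$ to the
first coordinate. Thus $\lambda_{vw}=\lambda_v\lambda_w$.

We identify $V$ with the subgroup of $nV$ which reads and changes only the first
coordinate. For $2\le i\le n$, the \emph{baker's map} $b_i$ removes the first
digit of the first coordinate and puts it in front of the $i$-th coordinate. By
\cite[Section 6.2]{HM}, the group $nV$ is generated by finitely many elements,
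each of which lies in $V$ or is one of the elements called $X_{0,i},X_{1,i}$
there. Relation (14) of \cite{HM} writes the latter in terms of $V$,
$\lambda_0(b_i)$ and $\lambda_{00}(b_i)$. Hence
\begin{equation}\label{eq:gen}
nV=\langle\,V,\ \lambda_0(b_i),\ \lambda_{00}(b_i)\mid 2\le i\le n\,\rangle .
\end{equation}
Since $nV$ is simple \cite{B3} and contains an involution, it has a finite
generating set $S$ consisting of involutions. We fix $S$ and write $|g|$ for
word length. Every endomorphism of $nV$ is Lipschitz for word length.

\subsection{Relations for parallel copies}

Put $\Delta_k(g)=\prod_{|w|=k}\lambda_w(g)$. Each $\Delta_k$ is an endomorphism.
Let $\rho_k\in V$ move the digit in position $k+1$ of the first coordinate to
the front. The following relations are checked by applying both sides to a
point.
\[
\begin{array}{lll}
(\mathrm{R}1)\quad & \Delta_k(g)=b_2^{-k}\,g\,b_2^{k} & \quad g\in V \medskip\\
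(\mathrm{R}2) & \rho_k=\rho_1\,b_2^{-1}\rho_{k-1}\,b_2 & \quad k\ge1 \medskip\\
(\mathrm{R}3) & \Delta_k(b_i)=b_i\,\rho_k & \quad 2\le i\le n \medskip\\
(\mathrm{R}4) & \Delta_k(\lambda_0(g))=\rho_k^{-1}\,\lambda_0(\Delta_k(g))\,\rho_k & \quad g\in nV
\end{array}
\]

\begin{lem}\label{lem:parallel}
We have $|\rho_k|=O(k)$, and for each $g\in nV$ the length $|\Delta_k(g)|$ is
bounded by a polynomial in $k$.
\end{lem}

\begin{proof}
The first claim follows from (R2). The elements $g$ which satisfy the second
form a subgroup. It contains $V$ by (R1) and the $b_i$ by (R3), and it is mapped
into itself by $\lambda_0$ by (R4). By \eqref{eq:gen} it is all of $nV$.
\end{proof}

\subsection{Circuits}

For $h\colon\{0,1\}^k\to\{0,1\}$ and $g\in nV$, put
$\Delta_h(g)=\prod_{h(w)=1}\lambda_w(g)$. This too is an endomorphism.

\begin{prop}\label{prop:circuit}
For each $g\in nV$ there is a polynomial $P_g$ such that
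$|\lambda_0(\Delta_h(g))|\le P_g(k+N)$ whenever $h\colon\{0,1\}^k\to\{0,1\}$ is
computed by a circuit with $N$ gates.
\end{prop}

\begin{proof}
We may assume that $N\ge3$ and, since $nV$ is perfect, that $g=[g_1,g_2]$. Put
$M=N+k$. In a word of length $M$, use the last $k$ digits for the input and the
first $N$ for the gates, with the output gate first. For each gate in turn, add
its value modulo $2$ to its own digit. This defines a permutation $\sigma$ of
$\{0,1\}^M$ such that $\sigma(0^Nw)$ begins with $h(w)$. We regard $\sigma$ as
an element of $V$. It is a product of $N$ factors, each involving at most three
digits. Each factor is conjugate, by a product of at most three elements
$\rho_i$ with $i<M$, to one of the finitely many permutations of $\{0,1\}^3$.
Hence $|\sigma|=O(NM)$.

Fix $\xi\in V$ which maps $0x$ to $00x$ for all $x\in\Can$. Then $\lambda_{0^N}$
is $\lambda_0$ followed by conjugation by $\xi^{N-1}$. By Lemma
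\ref{lem:parallel}, the two elements
\[
\lambda_{0^N}(\Delta_k(g_1))\qquad\text{and}\qquad
\sigma^{-1}\lambda_1(\Delta_{M-1}(g_2))\,\sigma
\]
have length polynomial in $M$. Both preserve every slab $[z]$ with $|z|=M$. The
first acts on $[z]$ as a copy of $g_1$ if $z$ begins with $0^N$, and trivially
otherwise. The second acts on $[z]$ as a copy of $g_2$ if $\sigma(z)$ begins
with $1$, and trivially otherwise. So their commutator is
$\lambda_{0^N}(\Delta_h(g))$, and conjugating by $\xi^{1-N}$ finishes the proof.
\end{proof}

\section{\label{sec:almost}Almost fixed points}

In this section and the next, $X$ admits an expander. We fix $r,\gamma,m$ and
permutations as in Proposition \ref{prop:explicit}, together with the constant
$c<1$ which Lemma \ref{lem:walk} gives for $r$ and $\gamma$. We also fix a
multiple $L_0$ of $m$ and a surjection $F_0\colon\{0,1\}^{L_0}\to S$.

Let $k\ge1$ be a parameter. Let $T$ be the least multiple of $m$ with
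$T\ge k\log_2(2r)$, and put $\Omega_j=\{0,1\}^{L_0+jT}$ for $0\le j\le k$. On
each $\Omega_j$ we have the walk $(\tau_u)$ of length $k$, indexed by
$u\in\{0,1\}^T$. Writing $\Omega_{j+1}=\Omega_j\times\{0,1\}^T$, we define maps
$F_j\colon\Omega_j\to nV$ by
\[
F_{j+1}(\omega,u)=\lambda_0\bigl(F_j(\omega)\bigr)\,
\lambda_1\bigl(F_j(\tau_u\omega)\bigr).
\]
All the elements $F_j(\omega)$ are involutions.

\begin{lem}\label{lem:short}
There is a polynomial $P$ such that $|\lambda_{0v}(F_j(\omega))|\le P(k)$ for
all $k$, all $\omega\in\Omega_j$ and all binary words $v$ with $|v|+j=k$.
\end{lem}

\begin{proof}
We have $F_j(\omega)=\prod_{|w|=j}\lambda_w(s_w)$, where $s_w\in S$ is found as
follows. Start with $\omega$ and read $w$ from left to right. At each digit,
write the current word as $(\omega',u)$ and replace it by $\omega'$ if the digit
is $0$ and by $\tau_u\omega'$ if it is $1$. At the end apply $F_0$. All these
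words have length $O(k^2)$, and at most $k^2$ steps of the walks are used. For
$s\in S$, let $h_s$ be the indicator function of
$\{vw\mid s_w=s\}\subseteq\{0,1\}^k$. By Proposition \ref{prop:explicit}, it is
computed by a circuit of size polynomial in $k$, uniformly in $\omega$ and $v$.
Since $\lambda_{0v}(F_j(\omega))=\prod_{s\in S}\lambda_0(\Delta_{h_s}(s))$,
Proposition \ref{prop:circuit} applies.
\end{proof}

Given an action of $nV$ on $X$, put $D(x)=\max_{s\in S}\ell(s,x)$. Then
$\ell(g,x)\le|g|\,D(x)$ for all $g\in nV$.

\begin{prop}\label{prop:almost}
There is a constant $C$ such that, for every action of $nV$ on $X$ and every
$x\in X$, there is $y\in X$ with
\[
d(x,y)\le C\,D(x)\qquad\text{and}\qquad
\max_{s\in S}\ell(\lambda_0(s),y)\le\tfrac12D(x).
\]
\end{prop}

\begin{proof}
Choose $k$ so large that $2^{L_0/2}(\theta^k+4kc^k)P(k)\le1/2$, and put
$B=P(k)D(x)$. For $j=k,k-1,\dots,0$ we construct a point $x_j$ and a word $v_j$
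of length $k-j$. With the notation
\[
\alpha_j^2=\E_{\omega\in\Omega_j}\,
\ell\bigl(\lambda_{0v_j}(F_j(\omega)),x_j\bigr)^2,
\]
they will satisfy
\begin{itemize}
\item[(i)] $\ell(g,x_j)\le\ell(g,x)$ for every $g$ supported in $[0v_j]$,
\item[(ii)] $d(x_j,x_{j+1})\le B/2$ and $\alpha_j\le\theta\alpha_{j+1}+4c^kB$,
if $j<k$.
\end{itemize}
Start with $x_k=x$ and $v_k$ empty. Then $\alpha_k\le B$ by Lemma
\ref{lem:short}.

Suppose that $z=x_{j+1}$ and $v=v_{j+1}$ have been found. For
$\omega\in\Omega_j$ put
\[
a_\omega=\lambda_{0v0}(F_j(\omega)),\qquad
a'_\omega=\lambda_{0v1}(F_j(\omega)).
\]
These involutions move $z$ by at most $B$, by (i) and Lemma \ref{lem:short}.
Those of the first kind commute with those of the second, and
$\lambda_{0v}(F_{j+1}(\omega,u))=a_\omega a'_{\tau_u\omega}$. We apply Lemma
\ref{lem:involutions} to $a_\omega$ and $a'_{\tau_u\omega}$ and average over
$\omega$ and $u$. After replacing $\omega$ by $\tau_u^{-1}\omega$ in one of the
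two terms, we obtain
\[
\E\,\ell\bigl(a_\omega,\md(z,a'_{\tau_u\omega}z)\bigr)^2
+\E\,\ell\bigl(a'_\omega,\md(z,a_{\tau_u^{-1}\omega}z)\bigr)^2
\le2\theta^2\alpha_{j+1}^2 .
\]
So one of the two terms is at most $\theta^2\alpha_{j+1}^2$. We treat the case
where it is the first, and put $v_j=v0$. In the other case we put $v_j=v1$,
exchange $a$ and $a'$, and use the last statement of Lemma \ref{lem:walk}.

Let $f(\omega)=\md(z,a'_\omega z)$. Its values lie within $B/2$ of $z$, so
$\|f\|\le B$. Let $\bar f$ be given by Lemma \ref{lem:walk}. Part (a), applied
at each $\omega$ to the convex function $\ell(a_\omega,\cdot)^2$, gives
\[
\E\,\ell(a_\omega,\bar f(\omega))^2
\le\E\,\ell(a_\omega,f(\tau_u\omega))^2\le\theta^2\alpha_{j+1}^2 .
\]
By part (b) there is $\omega_0$ such that the point $x_j=\bar f(\omega_0)$
satisfies
\[
\bigl(\E\,d(x_j,\bar f(\omega))^2\bigr)^{1/2}\le\|\bar f\|\le2c^kB .
\]
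Since $\ell(a_\omega,\cdot)$ is $2$-Lipschitz, the last two estimates give
$\alpha_j\le\theta\alpha_{j+1}+4c^kB$. Part (a) for the function $d(z,\cdot)$
gives $d(z,x_j)\le B/2$, so (ii) holds. If $g$ is supported in $[0v0]$, it
commutes with every $a'_\omega$. Part (a) for $\ell(g,\cdot)$ and
\eqref{eq:commute} then give $\ell(g,x_j)\le\ell(g,z)$, so (i) holds as well.

At the end of the construction $d(x,x_0)\le kB/2$ and
$\alpha_0\le(\theta^k+4kc^k)B$. As $F_0$ is onto $S$, our choice of $k$ gives
\[
\max_{s\in S}\ell(\lambda_{0v_0}(s),x_0)\le2^{L_0/2}\alpha_0\le\tfrac12D(x).
\]
For each of the $2^k$ words $v$ of length $k$, fix $e_v\in nV$ with
$\lambda_0(g)=e_v\lambda_{0v}(g)e_v^{-1}$ for all $g$. The point
$y=e_{v_0}x_0$ has the required properties, with $C=kP(k)/2+\max_v|e_v|$.
\end{proof}

\section{\label{sec:fixed}Fixed points for $nV$}

Let $K=\lambda_0(nV)$, the subgroup of elements supported in $[0]$.

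\begin{prop}\label{prop:relative}
There is a constant $C'$ such that, for every action of $nV$ on $X$ and every
$x\in X$, the group $K$ fixes a point within distance $C'D(x)$ of $x$.
\end{prop}

\begin{proof}
Consider the admissible bijection from $\Can^n$ to $[0]\cup[10]$ which is the
identity on $[0]$ and replaces the prefix $1$ by $10$ on $[1]$. The endomorphism
$\psi$ which it defines is conjugate to $\lambda_0$ and fixes every element of
$K$. By conjugacy, Proposition \ref{prop:almost} holds for $\psi$ in place of
$\lambda_0$, with a larger constant $C$.

Put $D_j(y)=\max_{s\in S}\ell(\psi^j(s),y)$ and $y_0=x$. Given $y_j$, apply the
proposition to the action in which $g$ acts as $\psi^j(g)$. We get $y_{j+1}$
with
\[
d(y_j,y_{j+1})\le C\,D_j(y_j),\qquad D_{j+1}(y_{j+1})\le\tfrac12D_j(y_j).
\]
So the $y_j$ converge to a point $y$ with $d(x,y)\le2C\,D(x)$. For $g\in K$,
\[
\ell(g,y_j)=\ell(\psi^j(g),y_j)\le|g|\,D_j(y_j)\le2^{-j}|g|\,D(x),
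\]
and hence $gy=y$.
\end{proof}

What remains is a standard fragmentation argument. Let $U_1,U_2,U_3$ be a
partition of $\Can^n$ into three slabs, and let $K_i$ be the subgroup which
fixes $U_i$ pointwise. Each $K_i$ is conjugate to $K$.

\begin{lem}\label{lem:fragment}
We have $nV=K_1K_2K_1\cup K_3K_2K_1$.
\end{lem}

\begin{proof}
Let $g\in nV$. Choose a box $U$ which is a proper subset of the complement of
$g(U_1)$ and lies in a single slab $U_l$. Choose $i\in\{1,3\}$ with $i\ne l$. By
(E), some $g_1\in K_i$ maps $U$ onto $U_2$. Then $g_1g(U_1)$ is a proper subset
of the complement of $U_2$, and so is $U_1$. By (E) again, some $g_2\in K_2$
agrees with $(g_1g)^{-1}$ on $g_1g(U_1)$. Thus $g_2g_1g\in K_1$.
\end{proof}

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $X$ be a complete uniformly convex Busemann space which
admits an expander. Then every isometric action of $nV$ on $X$ has a fixed
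point. Moreover there is a constant $C''$, independent of the action, such that
every $x\in X$ lies within $C''D(x)$ of a fixed point.
\end{thm}

\begin{proof}
By Proposition \ref{prop:relative} and conjugacy, each $K_i$ fixes a point
within $C_1D(x)$ of $x$, for a constant $C_1$. So the elements of $K_i$ move $x$
by at most $2C_1D(x)$. By Lemma \ref{lem:fragment}, the orbit of $x$ lies within
$6C_1D(x)$ of $x$. Its circumcenter is the required fixed point.
\end{proof}

\begin{rem}
The theorem is false for $n=1$, already for Hilbert spaces \cite{Fa}. The
constant $C''$ depends on $X$ only through the modulus $\kappa$ and the graphs
of the expander, with their constant $\gamma$.
\end{rem}

\section{Consequences}

\subsection{Examples}

We recall three sources of expanders. Izeki and Nayatani \cite{IN} attach to a
complete $\mathrm{CAT}(0)$ space $X$ an invariant $\delta(X)\in[0,1]$. They show
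that the spectral gap of a finite graph with respect to $X$ is at least
$1-\delta(X)$ times its usual spectral gap. So if $\delta(X)<1$, every classical
expander is an expander for $X$. The invariant vanishes when all tangent cones
are Hilbert spaces. Next, Lafforgue \cite{La} and Mendel and Naor \cite{MN1}
construct graphs which are expanders for every uniformly convex Banach space.
Finally, Mendel and Naor \cite{MN2} construct a complete $\mathrm{CAT}(0)$ space
which admits an expander, but for which random regular graphs are not expanders.

\begin{cor}
For $n\ge2$, every isometric action of $nV$ on one of the following spaces has a
fixed point:
\begin{itemize}
\item a complete $\mathrm{CAT}(0)$ space with $\delta(X)<1$, such as a Hadamard
manifold of finite or infinite dimension,
\item the $\mathrm{CAT}(0)$ space of \cite{MN2},
\item a uniformly convex Banach space.
\end{itemize}
\end{cor}

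\subsection{Comparison with residually finite groups}

\begin{cor}\label{cor:rf}
Let $\mathcal X$ be a class of uniformly convex Busemann spaces which is closed
under rescaling, finite $\ell^2$-powers and pointed ultralimits. Suppose that
some infinite, finitely generated, residually finite group $\Lambda$ has a fixed
point in each of its actions on a member of $\mathcal X$. Then so does $nV$, for
every $n\ge2$.
\end{cor}

\begin{proof}
We give the usual argument which shows that each $X\in\mathcal X$ admits an
expander. Define $D$ using a finite generating set of $\Lambda$. There is $C$
such that, in every action of $\Lambda$ on a member of $\mathcal X$, each point
$x$ is within $C\,D(x)$ of a point $y$ with $D(y)\le D(x)/2$. Otherwise we
rescale counterexamples so that $D(x)=1$, and their ultralimit is an action with
$D\ge1/2$ everywhere. By iteration, each $x$ is within $2C\,D(x)$ of a fixed
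point.

For a finite quotient $\Omega$ of $\Lambda$, apply this to the translation
action on $X^\Omega$ with the normalized $\ell^2$-metric. The fixed points are
the constant maps, so $\|f\|\le4C\,D(f)$. Hence the generators act on $\Omega$
by $16C^2$-expanding permutations. Since $\Omega$ can be arbitrarily large,
Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Twisted groups}

Let a group $\Gamma$ act faithfully on a countable set $I$. The twisted
Brin--Thompson group $IV_\Gamma$ of Belk and Zaremsky \cite{BZ} is defined like
$nV$, with $\Can^I$ in place of $\Can^n$. A box now has finitely many nonempty
prefixes, and an admissible map may permute the coordinates by an element of
$\Gamma$ between removing the old prefixes and adding the new ones. By
\cite{BZ}, this group is simple and contains $\Gamma$. It is finitely generated
if $\Gamma$ is finitely generated and has finitely many orbits on $I$.

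\begin{thm}
Suppose that $|I|\ge2$ and that $IV_\Gamma$ is finitely generated. Then Theorem
\ref{thm:main} holds for $IV_\Gamma$. In particular, every countable group
embeds in a finitely generated simple group which has the fixed point property
on every uniformly convex Busemann space that admits an expander.
\end{thm}

\begin{proof}
Name two of the coordinates $1$ and $2$. The only statement whose proof changes
is Lemma \ref{lem:parallel}. Relations (R1)--(R4) still hold, so the elements
$g$ for which $|\Delta_k(g)|$ is polynomially bounded form a subgroup $H$ that
is mapped into itself by $\lambda_0$. As before, $H$ contains the untwisted
group $IV$, which is a union of groups $nV$. If $q\in\Gamma$ fixes the
coordinate $1$, then $\Delta_k(q)=q$. If $q$ sends the coordinate $i\ne1$ to
$1$, then
\[
\Delta_k(q)=\rho_{k-1}\cdots\rho_2\,\rho_1\;q\;b_i^{k},
\]
because $\rho_{k-1}\cdots\rho_1$ reverses the first $k$ digits. So $H$ contains
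$\Gamma$ and $\lambda_0(\Gamma)$. Every element of $IV_\Gamma$ is a product of
an element of $IV$ and of twists on single boxes, and a twist on a proper box is
conjugate under $IV$ to an element of $\lambda_0(\Gamma)$. Thus $H=IV_\Gamma$.

For the last statement, embed the given group in an infinite finitely generated
group $\Gamma$ and take $I=\Gamma$.
\end{proof}

\section{The case of a general $\mathrm{CAT}(0)$ space}

The expander enters the proof only through the walks $\tau_u$ in Section
\ref{sec:almost}. Without it, one can take $\tau_u\omega$ to be independent of
$\omega$, and the halving argument goes through in any $X$. But the words which
index $F_j$ then double in length at each level, and Lemma \ref{lem:short} is
lost. We have not found a way around this. By Theorem \ref{thm:main}, an action
of some $nV$ with $n\ge2$ on a complete $\mathrm{CAT}(0)$ space without a fixed
point would exhibit a $\mathrm{CAT}(0)$ space that admits no expander, and so
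would answer the question of \cite{MN2} in the negative.

\end{document}
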